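\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\bM}{\mathbb{M}}\newcommand{\bB}{\mathbb{B}}
\newcommand{\bT}{\mathbb{T}}\newcommand{\bD}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fus}{\mathscr{F}}\newcommand{\sm}{\mathsf{m}}
\newcommand{\uf}{\mathrm{uf}}\newcommand{\val}{\operatorname{val}}
\newcommand{\hol}{\operatorname{hol}}\newcommand{\Tr}{\operatorname{Tr}}
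\newcommand{\wo}{\overline{w}_0}

\title[Geometric Satake for surfaces]{A geometric Satake correspondence for surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected simple group with Langlands dual $H$, and let $\Sigma$ be a compact oriented surface with non-empty boundary and a possibly empty set of special points. We define a fusion product on the top cycles of the Goncharov--Shen surface affine Grassmannian, which parametrizes $H(\C((z)))$-local systems on $\Sigma$ with lattices along the boundary. We prove that the resulting ring is the function ring of the moduli space $\A_{G,\Sigma}$ of decorated twisted $G$-local systems, and that the top cycles are the theta functions. As applications, we show that theta bases are compatible with inclusions of subsurfaces, and that bracelets of any Lie type, along loops whose complementary components all meet the boundary, are theta functions. In particular they are positive in every cluster.
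\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The cluster algebra of the moduli space $\A_{G,\Sigma}$ \cite{FG06,GS19} has a topological model when $G$ has small rank. Muller \cite{Mul16} related it to a skein algebra for $\mathfrak{sl}_2$, and Ishibashi and Yuasa did so for $\mathfrak{sl}_3$ and $\mathfrak{sp}_4$ \cite{IY23,IY25}. They used webs to prove Laurent positivity in the clusters coming from triangulations, and to look for a uniform description of the cluster variables. For a general $G$, the theta basis of Gross--Hacking--Keel--Kontsevich \cite{GHKK} contains all cluster monomials and is positive in all clusters. However, it is defined by the scattering diagram of a quiver, and the surface is not visible in it.

Goncharov and Shen \cite{GS15} proposed a model on the side of the dual group $H$. They introduced the \emph{surface affine Grassmannian} $\mathrm{Gr}_{H,\Sigma}$, and showed that its top components, which are usually infinite-dimensional, are indexed by the same tropical points as a basis of $\cO(\A_{G,\Sigma})$. They expected this to come from a canonical duality. In this paper we establish such a duality as an isomorphism of rings.

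\subsection{Comparison of fusion and cluster algebras}
Put $\cK=\C((z))$ and $\cO=\C[[z]]$. A point of $\mathrm{Gr}_{H,\Sigma}$ is an $H(\cK)$-local system on $\Sigma$ with a flat reduction to $H(\cO)$ along each component of the boundary minus the special points. We place two top cycles at two points of the $z$-line and let the points collide. The limit is a finite sum of top cycles with positive multiplicities. This defines the \emph{fusion ring} $\Fus_{H,\Sigma}$ (Section~\ref{sec:fusion}).

We call $\Sigma$ \emph{ample} if each boundary component has at least two special points and $\Sigma$ is not a biangle. Adding special points embeds both $\Fus_{H,\Sigma}$ and $\cO(\A_{G,\Sigma})$ into the rings of an ample surface.

\begin{introthm}[Geometric Satake for surfaces: Sections~\ref{sec:comparison} and~\ref{sec:sub}]\label{thm:main}
For any simply connected simple group $G$ and any compact oriented surface $\Sigma$ with non-empty boundary, there is a canonical isomorphism of rings
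\[
\Theta\colon \Fus_{H,\Sigma}\otimes\C\xrightarrow{\ \sim\ }\cO(\A_{G,\Sigma}).
\]
Moreover,
\begin{itemize}
\item $\Theta$ is equivariant for the mapping class group, preserves the gradings at the special points, and is compatible with adding special points;
\item if $\Sigma$ is ample, then $\Theta$ maps the top cycles bijectively onto the theta functions that are regular on $\A_{G,\Sigma}$;
\item if $\Sigma$ is triangulable, then every cluster monomial is the image of a top cycle, and the image of every top cycle is a positive Laurent polynomial in every cluster.
\end{itemize}
\end{introthm}

Without special points, the theorem concerns the $G$-character variety of a punctured surface. Its function ring is the fusion ring of $H(\cK)$-local systems whose peripheral monodromies fix lattices. For $G=Sp_4$, the boundary-localized skein algebra of \cite{IY25} at $q=1$ is a localization of $\cO(\A_{G,\Sigma})$ when there are at least two special points \cite{IOS,IY25}. It is therefore a localization of the fusion ring of $SO_5$.

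\subsection{Subsurfaces and bracelets}
A web on a subsurface is a web on the whole surface. There is no evident counterpart for theta functions, since enlarging the surface adds infinitely many walls. Theorem~\ref{thm:main} supplies one.

\begin{introthm}[Locality: Section~\ref{sec:sub}]\label{thm:local}
Cut an ample surface $\Sigma$ along ideal arcs into triangulable, possibly disconnected surfaces $\Sigma'$ and $\Sigma''$, so that each arc has one side in each of them. Suppose that the components of $\Sigma'$ are ample, and that each component of $\Sigma''$ contains a boundary interval of $\Sigma$. Then the restriction map $\cO(\A_{G,\Sigma'})\to\cO(\A_{G,\Sigma})$ sends theta functions to theta functions.
\end{introthm}

For a dominant weight $\lambda$, let $\sm_\lambda$ be the class function on $G$ whose restriction to a maximal torus is the orbit sum $\sum_{\mu\in W\lambda}e^\mu$. For a simple loop $\gamma$, we call $\sm_\lambda(\hol_\gamma)$ a \emph{bracelet}. For $SL_2$ these are the usual Chebyshev polynomials of the trace.

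\begin{introthm}[Bracelets are theta functions: Section~\ref{sec:bracelets}]\label{thm:bracelets}
Let $\gamma_1,\dots,\gamma_r$ be disjoint oriented simple loops such that each component of their complement meets $\partial\Sigma$. For any dominant weights $\lambda_1,\dots,\lambda_r$, the function $\prod_i\sm_{\lambda_i}(\hol_{\gamma_i})$ is the image of a top cycle under $\Theta$. In particular, if $\Sigma$ is triangulable, the trace of $\hol_{\gamma_i}$ in any representation is a positive Laurent polynomial in every cluster.
\end{introthm}

Fock and Goncharov \cite{FG06} expected such functions to belong to the canonical basis, and Mandel and Qin \cite{MQ} proved this for $SL_2$. For general $G$, positivity of traces was known in the charts attached to triangulations \cite{FG06,IO23}. For $Sp_4$, the traces of $\hol_\gamma^n$ in the two fundamental representations are $\sm_{n\varpi_1}$ and $\sm_{n\varpi_2}+1$. So, at $q=1$ and for the loops above, the positivity of geometric bracelets in \cite[Theorem 3]{IY25} extends to all clusters. We do not treat the quantum case or closed surfaces.

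\subsection{Method and earlier work}
Multiplying cycles in the Beilinson--Drinfeld Grassmannian goes back to Anderson \cite{And03}. Baumann, Kamnitzer and Knutson \cite{BKK} proved that for Mirkovi\'c--Vilonen cycles this gives the product of $\C[N]$. They suggested a relation with theta functions, and Kamnitzer \cite{Kam22} pointed to loop spaces as a reason for it. The cells of Section~\ref{sec:fusion} are those of \cite{GS15}. Keel and Yu \cite{KY} expressed the theta product of smooth affine skew-symmetric cluster varieties by counts of non-archimedean curves.

We also use non-archimedean discs, but we do not count them. A non-zero fusion multiplicity produces a solution of a system of Bethe-type equations, and a form of Weil reciprocity turns this solution into a tropical curve. We then show that an associative product supported on such curves is determined by a few multiplicities, each equal to $0$ or $1$. The argument is the same in all Lie types.

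\subsection*{Organization of the paper}
Section~\ref{sec:cluster} collects the results that we quote. In Section~\ref{sec:fusion} we construct the fusion ring, and in Section~\ref{sec:trop} we attach tropical curves to its structure constants. Section~\ref{sec:comparison} identifies these constants with those of the theta basis. Theorems~\ref{thm:main} and~\ref{thm:local} are proved in Section~\ref{sec:sub}, and Theorem~\ref{thm:bracelets} in Section~\ref{sec:bracelets}.

\subsection*{Notation on surfaces and groups}
Let $\bM\subset\partial\Sigma$ be the set of special points and $\bB$ the set of components of $\partial\Sigma\setminus\bM$. These are boundary intervals and unmarked circles. The stack $\A_{G,\Sigma}$ parametrizes twisted $G$-local systems with a decorated flag at each special point. Its open part $\A^\times_{G,\Sigma}$ is given by the genericity of the pair of flags at the ends of each boundary interval.

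The group $H$ is adjoint. Fix a pinning of $H$, with Borel subgroup $B=TU$ and lift $\wo$ of the longest Weyl element. The cocharacter lattice $P$ of $T$ is the weight lattice of $G$. We write $P_+$ for the dominant weights, $\lambda^*=-w_0\lambda$, and $\varrho$ for half the sum of the positive roots of $H$. The ring $\cO(\A_{G,\Sigma})$ is graded by $P_+^{\bM}$. A function has degree $0$ at $m\in\bM$ if and only if it does not depend on the decorated flag at $m$.

\section{Cluster structures and theta functions}\label{sec:cluster}

\subsection{The dual moduli space}
Choose a base point in each element of $\bB$. The fundamental groupoid on these base points is free. Let $S$ be the variety of homomorphisms from it to $H$. A choice of free generators identifies $S$ with a power of $H$, and thus makes it a group. We write $g(c)$ for the holonomy of $g\in S$ along a path $c$. The gauge group $H^\bB$ acts by $g(c)\mapsto h_bg(c)h_{b'}^{-1}$, where $c$ runs from $b$ to $b'$. For $m\in\bM$, let $c_m$ be the boundary path through $m$ joining the two adjacent base points.

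In the rest of this section $\Sigma$ is ample. Put
\[
Y=\{g\mid g(c_m)\in\wo B\text{ for all }m\},\qquad
S^\circ=\{g\mid g(c_m)\in B\wo B\text{ for all }m\}.
\]
The gauge action gives an isomorphism $U^\bB\times Y\cong S^\circ$. The smooth affine variety $Y$ is the space $\mathcal{P}_{H,\Sigma}$ of framed local systems with pinnings \cite{GS19}, and the holonomies are its Wilson lines \cite{IO23}. On $Y$ we write $g(c_m)=\wo t_mu_m$ with $t_m\in T$ and $u_m\in U$.

A decorated triangulation gives cluster variables $A_i$ on $\A_{G,\Sigma}$ and cluster Poisson coordinates $X_i$ on $Y$, with a common index set $I\supset I_\uf$. Let $M=\Z^I$, with basis $(f_i)$. We regard $p\in M$ both as the exponent of a monomial $A^p$ and as a cocharacter of the torus $\bT$ with coordinates $X_i$. For a Laurent polynomial $F$ in the $X_i$, let $\val_pF$ be its generic valuation on $z^p\bT(\cO)$.

We quote the following facts.

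\begin{enumerate}
\item[(C1)] \emph{Duality} \cite{GS19}. There are linearly independent $v_k\in M$, $k\in I_\uf$, such that $A^{v_k}$ is the ratio of the two monomials in the exchange relation for $A_k$. On the torus $\bT_k$ adjacent to $\bT$, the function $X_i$ is a monomial times $(1+X_k)^{(v_k)_i}$. There are $d_k>0$ with $d_j(v_k)_j=-d_k(v_j)_k$ for $j,k\in I_\uf$. Both cluster structures are invariant under mapping classes and diagram automorphisms, and the Donaldson--Thomas transformation is a cluster transformation.

\item[(C2)] \emph{Function rings}. The ring $\cO(Y)$ is the upper cluster Poisson algebra \cite{She22}, and $\cO(\A^\times_{G,\Sigma})$ is the upper cluster algebra \cite{IOS}. The second statement also follows from the first, by normalization along the finite map $\A_{G,\Sigma}^\times\to\mathcal{P}_{G/Z(G),\Sigma}$.

\item[(C3)] \emph{Weights} \cite{GS19}. The group $T^\bB$ acts on $Y$ by rescaling the frozen $X_j$. Each $t_m$ is monomial on $\bT$, and $\lambda_m(p):=w_0\val_p(t_m)$ is the degree of $A^p$ at $m$. The kernel of $\lambda\colon M_\Q\to P_\Q^\bM$ is spanned by the $v_k$.

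\item[(C4)] \emph{Potentials} \cite{GS15,GS19}. The simple root coordinates of the $u_m$ are functions $W_j$ indexed by the frozen indices. Each $W_j$ is $X_j$ times a Laurent polynomial in the unfrozen coordinates. We have $W_j=\pm X_j$ for a suitable decorated triangulation, in which one triangle cuts off the corresponding point $m$. Put
\[
\Xi=\{p\in M\mid \val_pW_j\ge0\text{ for all frozen }j\}.
\]
Then $p\in\Xi$ if and only if all $u_m$ lie in $U(\cO)$ on $z^p\bT(\cO)$. In that case all $\lambda_m(p)$ are dominant.

\item[(C5)] \emph{Gluing} \cite{GS19,IO23}. Gluing surfaces along boundary intervals amalgamates their seeds. On the spaces $Y$, it identifies the two trivializations along a glued interval up to a constant element of $H$, and multiplies the two frozen coordinates that are glued. In the quiver of a triangle, every vertex on a side is joined to a vertex not on that side.
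\end{enumerate}

Inverting all the $X_i$ changes the signs of the $v_k$ and does not affect the upper cluster algebras. We use the convention singled out by (C4), and label the summands of $\cO(G/U_G)$ so that (C3) holds without a twist by $*$.

By (C4), $\Xi$ is a monoid. Any finite subset of $M$ is moved into $\Xi$ by adding a large multiple of $\sum_{j\notin I_\uf}f_j$.

\begin{lem}\label{lem:charts}
Every cluster torus is a principal open subset of $Y$. The complement of $\bT\cup\bigcup_k\bT_k$ has codimension at least two, and $\bT_k\setminus\bT=\{1+X_k=0\}$. The form $\Omega_Y=\bigwedge_id\log X_i$ is regular and nowhere zero on $Y$.
\end{lem}
\begin{proof}
By (C2) and \cite[\S3]{GHK15}, $\cO(Y)$ is the intersection of $\cO(\bT)$ and the rings $\cO(\bT_k)$. Since the $v_k$ are independent, some monomial $F$ vanishes along all the divisors $\{1+X_k=0\}\subset\bT_k$. Then $\cO(Y)[1/F]=\cO(\bT)$, and the same argument applies in every seed. The ring $\cO(Y)$ is normal and is defined by the valuations of the prime divisors of these tori. Hence every prime divisor of $Y$ meets one of them. Finally, mutation preserves $\Omega_Y$ up to sign.
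\end{proof}

\subsection{Theta functions}
Let $N^+=\Z_{\ge0}^{I_\uf}\setminus\{0\}$, with basis vectors $e_k$ and the componentwise order. Put
\[
v(n)=\sum_kn_kv_k,\qquad \langle n,p\rangle=\sum_kd_kn_kp_k .
\]
Then $\langle n,v(n')\rangle$ is skew-symmetric in $n$ and $n'$. We recall what we need from \cite{GHKK}.

The cluster scattering diagram in $M_\R$ consists of the initial walls $(e_k^\perp,1+A^{v_k})$ and of outgoing walls. An outgoing wall is a closed convex cone in some $n^\perp$, not containing $v(n)$, with a power series in $A^{v(n)}$ attached. Only finitely many walls are non-trivial to any given order. The walls may be taken invariant under translation by the frozen $f_j$.

We traverse broken lines backwards from their endpoints. A broken line with initial exponent $p$ and final exponent $p+v(n)$ is then a piecewise linear ray which starts with velocity $p+v(n)$ and ends with velocity $p$. At each bend the velocity changes by $-v(n')$ for some $n'\in N^+$, and the bend lies on a wall contained in $n'^\perp$.

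The theta functions $\theta_p$, $p\in M$, have the following properties.
\begin{enumerate}
\item[(T1)] We have $\theta_p\in A^p(1+\sum_{n\in N^+}\Z_{\ge0}A^{v(n)})$, and $\theta_p=A^p$ if $p_k\ge0$ for all $k\in I_\uf$. If $p\neq0$, then $\theta_p$ has no constant term, since a broken line never has zero velocity.
\item[(T2)] By (C1), they form a basis of the upper cluster algebra. This basis contains the cluster monomials and is positive in every cluster. It does not depend on the seed, and under mutation the labels transform as the valuations of the $X_i$.
\item[(T3)] We have $\theta_p\theta_q=\sum_{n\ge0}\alpha(p,q;n)\theta_{p+q+v(n)}$ with $\alpha(p,q;0)=1$. The number $\alpha(p,q;n)$ is a weighted count of pairs of broken lines with initial exponents $p,q$ and final exponents summing to $r=p+q+v(n)$. Their common endpoint is generic and arbitrarily close to $r$ \cite[\S6]{GHKK}.
\end{enumerate}

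\section{The fusion ring of the surface affine Grassmannian}\label{sec:fusion}

\subsection{Cycles}
Let $K_N$ be the kernel of $S(\cO)\to S(\cO/z^N)$. A \emph{cylinder} $Z\subset S(\cK)$ is the preimage of an irreducible subvariety of finite type of the ind-variety $S(\cK)/K_N$, for some $N$. We put
\[
\dim Z=\dim(Z/K_N)-N\dim S,
\]
which does not depend on $N$.

\begin{dfn}
The \emph{surface affine Grassmannian} $\mathrm{Gr}_{H,\Sigma}$ is the quotient by $H(\cO)^\bB$ of the set of $g\in S(\cK)$ whose holonomy along each unmarked circle lies in $H(\cO)$. A \emph{cycle} is a closed $H(\cO)^\bB$-stable cylinder in this set. Its weight $\lambda_m(Z)\in P_+$ at $m\in\bM$ is defined by $g(c_m)\in H(\cO)z^{\lambda_m(Z)}H(\cO)$ for generic $g\in Z$. A cycle is a \emph{top cycle} if
\[
\dim Z=d(\lambda(Z)),\qquad\text{where}\quad d(\lambda)=\sum_{m\in\bM}\langle\varrho,\lambda_m\rangle .
\]
We denote by $\Fus_{H,\Sigma}$ the free abelian group on the top cycles.
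\end{dfn}

In \cite{GS15} the lattices are placed at the special points. We have moved each of them to the next boundary interval.

\begin{lem}\label{lem:add}
Let $\Sigma^+$ be obtained by adding a special point $m$. The cycles of $\Sigma$ correspond bijectively to the cycles of $\Sigma^+$ with $\lambda_m=0$. This bijection preserves dimensions and the other weights.
\end{lem}
\begin{proof}
If $m$ lies on an unmarked circle, then $S$ does not change and the two definitions agree. Otherwise $m$ creates a new base point, and we take $c_m$ as an additional free generator, so that $S^+=S\times H$. By gauge invariance at the new base point, the cycles with $\lambda_m=0$ are exactly the sets $Z\times H(\cO)$.
\end{proof}

This bijection will clearly respect fusion. \emph{From here to the end of Section~\ref{sec:comparison}, we therefore assume that $\Sigma$ is ample.}

\subsection{Top cycles and tropical points}
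For $p\in M$, define the \emph{cell}
\[
C_p=U(\cO)^\bB\times z^p\bT(\cO)\subset S^\circ(\cK).
\]

\begin{lem}\label{lem:dim}
The cell $C_p$ is a cylinder of dimension $d(\lambda(p))$.
\end{lem}
\begin{proof}
The set $U^\bB\times\bT$ is principal open in $S$, and its equation has constant valuation on $C_p$. Regular functions on $S$ have bounded poles on $C_p$. So the finitely many valuation conditions defining $C_p$ are preserved by $K_N$ for large $N$, and $C_p$ is a cylinder.

Let $\Omega_S$ be a Haar form on $S$, and write $\Omega_S=\chi\,du\wedge\Omega_Y$. The tangent space of $C_p$ at a point is the $\cO$-lattice spanned by the vectors $\partial_u$ and $X_i\partial_{X_i}$. Comparing it with the tangent lattice of the $S(\cO)$-orbit gives $\dim C_p=-\val_p\chi$.

By Lemma~\ref{lem:charts}, $\chi$ is a unit on $Y$. Hence it is a monomial, and $\val_p\chi=0$ for $p=v_k$. By (C3), up to a constant, $\chi=\prod_mt_m^{a_m}$ with rational characters $a_m$. The forms $\Omega_S$ and $\Omega_Y$ are $T^\bB$-invariant, and $du$ has weight $2\varrho$ at each interval. This gives $a_m^*+a_{m'}=2\varrho$ for consecutive special points $m,m'$. Invariance under the rotations of the boundary components gives $a_m=a_{m'}$, and invariance under the diagram automorphism $*$ gives $a_m^*=a_m$. So $a_m=\varrho$, and $-\val_p\chi=-\sum_m\langle\varrho,w_0\lambda_m(p)\rangle=d(\lambda(p))$.
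\end{proof}

The next statement is the parametrization of \cite{GS15}. We prove it in the form that we need.

\begin{prop}\label{prop:top}
Every cycle satisfies $\dim Z\le d(\lambda(Z))$. The top cycles are exactly the closures $Z_p:=\overline{C_p}$ with $p\in\Xi$. They are distinct, and $\lambda(Z_p)=\lambda(p)$.
\end{prop}
\begin{proof}
For dominant $\lambda$, the set $U(\cO)z^\lambda\wo B(\cO)$ is open and dense in $H(\cO)z^\lambda H(\cO)$. Since $\Sigma$ is ample, the two ends of $c_m$ are distinct base points. So by gauge invariance, a generic $g$ in a cycle $Z$ has $g(c_m)$ in this open set for all $m$, with $\lambda=\lambda_m(Z)$. Thus $g\in U(\cO)^\bB\times Y(\cK)$, and all $u_m$ lie in $U(\cO)$.

The group $K_N$ is Zariski dense in $S$, so the $Y$-component of a generic $g$ lies in $\bT(\cK)$. Let $p$ be its valuation. Then $Z\subset\overline{C_p}$ and $\lambda(p)=\lambda(Z)$, and Lemma~\ref{lem:dim} gives the inequality. If equality holds, then $Z=\overline{C_p}$, and $p\in\Xi$ by (C4).

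Conversely, let $p\in\Xi$. By (C4), the closure of $H(\cO)^\bB C_p$ is a cycle of weight $\lambda(p)$. Its dimension is at most $d(\lambda(p))=\dim C_p$, so it equals $\overline{C_p}$. The cells are disjoint and open in their closures, so these closures are distinct.
\end{proof}

In particular, the top cycles do not depend on the choice of free generators. The definition of a cell makes sense for any cluster torus. The cell of $\bT_k$ whose label is the tropical mutation of $p$ shares a dense open subset with $C_p$, so it has the same closure.

\subsection{The fusion product}
Let $\varepsilon$ be a coordinate on $\mathbb{A}^1$ and put $f=z(z-\varepsilon)$. For a $\C[\varepsilon]$-algebra $R$, let $\widehat R$ be the $f$-adic completion of $R[z]$. For an affine variety $V$, define functors over $\mathbb{A}^1$ by
\[
\cL^+V(R)=V(\widehat R),\qquad \cL V(R)=V(\widehat R[1/f]).
\]
Let $K_N^f\subset\cL^+S$ be the subgroup of elements congruent to $1$ modulo $f^N$. Then $\cL S/K_N^f$ is a Beilinson--Drinfeld Grassmannian with level structure; see \cite{Zhu17}. Its fibre is $(S(\cK)/K_N)^2$ over $\varepsilon\ne0$, and $S(\cK)/K_{2N}$ over $\varepsilon=0$.

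Given $K_N$-invariant top cycles $Z,Z'$, let $\cZ$ be the closure of $Z/K_N\times Z'/K_N\times\mathbb{G}_m$ in this family. It lies over a Beilinson--Drinfeld Schubert variety, so it is of finite type, and it is flat over $\mathbb{A}^1$. We define the \emph{fusion product} $Z*Z'$ to be the cycle $[\cZ_0]$ of the special fibre.

Let $\widetilde\cZ\subset\cL S$ be the preimage of $\cZ$. It is a torsor over $\cZ$ under a pro-unipotent group. The multiplicities in $Z*Z'$ are therefore the lengths of the local rings of $\widetilde\cZ_0$ at its generic points. They depend neither on $N$ nor on the free generators.

\begin{prop}\label{prop:ring}
The product $Z*Z'$ is a sum of top cycles of weight $\lambda(Z)+\lambda(Z')$. It is commutative and associative.
\end{prop}
\begin{proof}
The group $\cL^+H^\bB$ has connected fibres and preserves $\cZ$, so each component $Z''$ of $\cZ_0$ is a cycle. By flatness, $\dim Z''=d(\lambda(Z)+\lambda(Z'))$. Applying $g\mapsto g(c_m)$ and using the special fibre of a Schubert variety, we get $\lambda_m(Z'')\le\lambda_m(Z)+\lambda_m(Z')$ in the dominance order. The inequality in Proposition~\ref{prop:top} forces equality for every $m$, so $Z''$ is a top cycle. Exchanging the two points gives commutativity.

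For associativity, place three top cycles $Z,Z',Z''$ at $0,\varepsilon_1,\varepsilon_2$, and take the closure over $\mathbb{A}^2$. By the same bound, the fibre over the origin has dimension at most that of the generic fibre. So every component of the divisor $\{\varepsilon_1=0\}$ dominates the line $\varepsilon_1=0$. By factorization over $\varepsilon_2\neq0$, this divisor is the family that computes $(Z*Z')*Z''$. Intersections with two Cartier divisors commute \cite[Theorem 2.4]{Ful}. By the dimension bound, this is here an equality of cycles. Hence $(Z*Z')*Z''=(Z*Z'')*Z'$.
\end{proof}

\begin{lem}\label{lem:one}
The cycle $Z_{p+q}$ has multiplicity one in $Z_p*Z_q$. The same holds if the labels are taken with respect to any other cluster torus.
\end{lem}
\begin{proof}
Consider the family
\[
\cC=\cL^+U^\bB\times z^p(z-\varepsilon)^q\cL^+\bT .
\]
It is integral and pro-smooth over $\mathbb{A}^1$. Its fibre is $C_p\times C_q$ over $\varepsilon\ne0$ and $C_{p+q}$ over $0$. So $\cC\subset\widetilde\cZ$, and the two schemes have the same generic point.

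Let $\delta\in\cO(S)$ be an equation of the complement of $U^\bB\times\bT$, with valuations $a$ on $C_p$ and $a'$ on $C_q$. The series $\delta(g)z^{-a}(z-\varepsilon)^{-a'}$ has no poles at the generic point of $\widetilde\cZ$, and hence none on $\widetilde\cZ$. The locus where it is a unit is open in $\widetilde\cZ$ and contains $\cC$. This locus is integral and lies in $\cL(U^\bB\times\bT)$, in which $\cC$ is closed. Hence it equals $\cC$. Thus the reduced scheme $C_{p+q}$ is open in $\widetilde\cZ_0$. The argument applies to every cluster torus.
\end{proof}

\section{Fusion and tropical curves}\label{sec:trop}

\subsection{Bethe equations}
Let $\Lambda=\C[[s,z]]$. Suppose that $Z''$ occurs in $Z*Z'$. Choose a point of $Z''$, and dense open subsets of $Z$ and $Z'$. There is an arc $\operatorname{Spec}\C[[s]]\to\cZ$ through the chosen point whose generic point lies in the product of the open subsets, with $\varepsilon=\varepsilon(s)\ne0$.

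This arc is an $S$-torsor on the $z$-line over $\C[[s]]$, with a level structure along $f^N=0$ and a trivialization away from $f=0$. By Hensel's lemma, the level structure extends to a section on an \'etale neighbourhood $V$ of the point $s=z=0$. We obtain
\begin{equation}\label{eq:arc}
g\in S(V\setminus\{f=0\})\subset S(\Lambda[1/f]).
\end{equation}
Its expansions at $z=0$ and $z=\varepsilon$ are $\C((s))$-points of the two open subsets, and its reduction modulo $s$ represents the chosen point.

Normalize the valuation on an algebraic closure of $\C((s))$ by $\val\varepsilon=1$. Let $\bD=\{\val z>0\}$ be the open unit disc.

\begin{prop}\label{prop:bethe}
Suppose that $Z_r$ occurs in $Z_p*Z_q$. Then there are
\begin{itemize}
\item finitely many points $\zeta\in\bD\setminus\{0,\varepsilon\}$, called \emph{roots};
\item for each root, a vector $n_\zeta=m_\zeta e_{k(\zeta)}$ with $m_\zeta>0$;
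\item units $a_i\in\Lambda^\times$ for $i\in I$,
\end{itemize}
such that $r=p+q+v(\sum_\zeta n_\zeta)$, and such that the functions
\begin{equation}\label{eq:bethe}
X_i(z)=a_i\,z^{p_i}(z-\varepsilon)^{q_i}\prod_\zeta(z-\zeta)^{v(n_\zeta)_i}
\end{equation}
satisfy $\operatorname{ord}_\zeta(1+X_{k(\zeta)})=m_\zeta$ at each root.
\end{prop}
\begin{proof}
Choose $N$ so large that $C_p$, $C_q$ and $C_r$ are $K_N$-invariant. Take $g$ as in \eqref{eq:arc}, with expansions in $C_p$ and $C_q$ and with reduction in $C_r$.

We first put $g$ in general position. Let $\psi$ be a big cell chart of $S$, defined on an open neighbourhood of $0$ in an affine space, with $\psi(0)=1$. For a complex vector $t$, we may replace $g$ by $g\,\psi(f^Nt)$ without changing the arc. Over $\C((s))$, the map $(z,t)\mapsto g(z)\psi(f(z)^Nt)$ is smooth. Its source is open in the product of a curve and an affine space. So the preimage of a closed set of codimension two projects into a hypersurface in the $t$-space, and some complex $t$ avoids that hypersurface. By Lemma~\ref{lem:charts}, we may thus assume that for each $z\in\bD\setminus\{0,\varepsilon\}$ with $g(z)\in S^\circ$, the $Y$-component of $g(z)$ lies in $\bT$ or in some $\bT_k$.

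The function $\delta=\prod_mt_m^{2\varrho}$ extends to $S$ as a product of extremal matrix coefficients, and it is an equation of $S\setminus S^\circ$. Its valuation on a cell is a linear function of the weight. By Weierstrass preparation, $\delta(g)$ is the product of a unit, powers of $z$ and $z-\varepsilon$, and a distinguished polynomial. Since $\lambda(r)=\lambda(p)+\lambda(q)$, reduction modulo $s$ shows that this polynomial has degree $0$. Hence $g\in S^\circ(\Lambda[1/f])$. Let $y$ be its $Y$-component.

Define the roots to be the points of $\bD\setminus\{0,\varepsilon\}$ at which $y\notin\bT$. At a root $\zeta$, we have $y(\zeta)\in\bT_k\setminus\bT$ for some $k=k(\zeta)$. Let $m_\zeta$ be the order of $1+X_k(y)$ there. By (C1), $X_i(y)$ has order $m_\zeta(v_k)_i$ at $\zeta$. It has order $p_i$ at $0$, order $q_i$ at $\varepsilon$, and order $0$ along $s=0$. Unique factorization in $\Lambda$ gives \eqref{eq:bethe}. Reducing \eqref{eq:bethe} modulo $s$ gives the formula for $r$.
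\end{proof}

We may therefore write
\[
Z_p*Z_q=\sum_{n\ge0}\varphi(p,q;n)\,Z_{p+q+v(n)},
\]
where we put $\varphi(p,q;n)=0$ if $p+q+v(n)\notin\Xi$. By Lemma~\ref{lem:one}, $\varphi(p,q;0)=1$.

\begin{lem}\label{lem:rankone}
If $p_k=-1$ and $q_k=2$, then $\varphi(p,q;\ell e_k)=\alpha(p,q;\ell e_k)=\delta_{\ell,1}$ for all $\ell\ge1$.
\end{lem}
\begin{proof}
Suppose that $\varphi(p,q;\ell e_k)\ne0$. All roots have index $k$, and $(v_k)_k=0$. So $z(1+X_k)=z+a_k(z-\varepsilon)^2$. This function has exactly one zero in $\bD$, counted with multiplicity, and hence $\ell\le1$.

The tropical mutation at $k$ sends $p_k$ to $-p_k$, and sends $p_i$ for $i\neq k$ to
\[
p_i+[(v_k)_i]_+p_k-(v_k)_i\min(p_k,0).
\]
So the sum of the mutations of $p$ and $q$ is the mutation of $p+q+v_k$. Lemma~\ref{lem:one} for $\bT_k$ gives $\varphi(p,q;e_k)=1$.

For $\alpha$, only the initial wall $e_k^\perp$ is relevant. The broken line of $q$ does not meet it. The broken line of $p$ crosses it once, with the factor $1+A^{v_k}$.
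\end{proof}

\subsection{Forks}
\begin{dfn}
A pair $(x,n)\in M_\R\times N^+$ is a \emph{branch} if $\langle n,x\rangle=0$ and, recursively, one of the following holds:
\begin{itemize}
\item $n$ is a multiple of some $e_k$;
\item there are $t\ge0$ and a decomposition $n=n_1+\dots+n_l$ with $l\ge2$, such that all $(x+tv(n),n_i)$ are branches.
\end{itemize}

A \emph{fork of type $(p,q;n)$} consists of the following data.
\begin{itemize}
\item A piecewise linear path in $M_\R$, the \emph{trunk}, which starts at $0$ and runs for a positive time.
\item Two piecewise linear rays issuing from its endpoint, the \emph{$p$-leg} and the \emph{$q$-leg}.
\item Finitely many branches $(x_i,n_i)$ with $\sum n_i=n$, attached at positive times to points $x_i$ of the trunk or the legs.
\end{itemize}
The velocity at a point is required to be $p+q$ on the trunk, $p$ on the $p$-leg and $q$ on the $q$-leg, plus the sum of the $v(n_i)$ over the branches attached beyond that point.
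\end{dfn}

\begin{prop}\label{prop:fork}
If $\varphi(p,q;n)\ne0$, then there is a fork of type $(p,q;n)$.
\end{prop}
\begin{proof}
Take the data of Proposition~\ref{prop:bethe}. For $w\in\bD$ and $t\ge0$, put
\[
x(w,t)=p\min(t,\val w)+q\min(t,\val(w-\varepsilon))+\sum_\zeta v(n_\zeta)\min(t,\val(w-\zeta)).
\]
This point depends only on the closed disc $\{\val(z-w)\ge t\}$.

Let $D=\{\val(z-w)>t\}$ be an open disc which contains a root and contains neither $0$ nor $\varepsilon$. Put $n_D=\sum_{\zeta\in D}n_\zeta$. We claim that $(x(w,t),n_D)$ is a branch.

Let $\zeta\in D$ be a root and $k=k(\zeta)$. Then $X_k(\zeta)=-1$. Taking valuations in \eqref{eq:bethe} gives
\[
0=x(w,t)_k+\sum_{\zeta'\in D,\ \zeta'\ne\zeta}v(n_{\zeta'})_k\bigl(\val(\zeta-\zeta')-t\bigr).
\]
Multiply by $d_km_\zeta$ and sum over the roots in $D$. We obtain
\[
0=\langle n_D,x(w,t)\rangle+\sum_{\zeta\ne\zeta'}\langle n_\zeta,v(n_{\zeta'})\rangle\bigl(\val(\zeta-\zeta')-t\bigr).
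\]
The last sum vanishes by skew-symmetry, so $\langle n_D,x(w,t)\rangle=0$.

If $D$ contains only one root, this proves the claim. Otherwise, the smallest closed disc containing these roots corresponds to a point $x(w,t)+t'v(n_D)$ with $t'>0$. The roots lie in at least two of its maximal open subdiscs, and the claim follows by induction on the number of roots.

Now take $x(0,t)$ with $0\le t\le1$ as the trunk, and $x(0,t)$ and $x(\varepsilon,t)$ with $t\ge1$ as the legs. Each root lies in a maximal open disc avoiding $0$ and $\varepsilon$. The corresponding closed disc contains $0$ or $\varepsilon$ and has $t>0$. These open discs give the branches. The velocities are read off from the formula for $x(w,t)$.
\end{proof}

\section{Fusion multiplicities and theta functions}\label{sec:comparison}

Fix $n\in N^+$, and let $\mathcal{H}$ be the finite set of hyperplanes $n'^\perp$ with $0<n'\le n$. Two of these coincide only if their normals are proportional.

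In this section, a \emph{cone} is a non-empty open convex cone in $M_\R$, invariant under translation by the frozen $f_j$. We say that $p\in\Xi$ is \emph{deep} in a cone $\Gamma$ if $p+v(n')\in\Gamma$ for all $0\le n'\le n$. The deep points form a semigroup. It contains a translate of every finite subset of $M$, so it generates $M$.

\begin{lem}\label{lem:vanish}
We have $\varphi(p,q;n)=\alpha(p,q;n)=0$ in each of the following cases.
\begin{enumerate}
\item The points $p,q$ are deep in a cone $\Gamma$ which does not meet $n^\perp$ and meets at most one member of $\mathcal{H}$.
\item The points $q$ and $p+q$ are deep in a chamber $\Gamma$ of $\mathcal{H}$, and $p+v(n)\in\overline\Gamma$.
\item The vector $n$ is not a multiple of any $e_k$, and $p,q$ are deep in a certain cone $\Gamma_n$. This cone depends only on $n$, and it meets $n^\perp$ but no other member of $\mathcal{H}$.
\end{enumerate}
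\end{lem}
\begin{proof}
By Proposition~\ref{prop:fork} and (T3), it suffices to exclude forks and pairs of broken lines. A pair of broken lines behaves like the two legs of a fork, starting near $p+q+v(n)$. In each of the three cases, this point lies in the given cone.

(1) All velocities lie in $\Gamma$, so the whole curve, apart from the origin of the trunk, lies in $\Gamma$. Hence every bend or branch is proportional to the normal of the one hyperplane meeting $\Gamma$, if there is one. Such vectors cannot sum to $n$.

(2) The trunk and the $q$-leg have velocities in $\Gamma$. So they stay in $\Gamma$ and carry no bend or branch. The $p$-leg then starts in $\Gamma$ with velocity $p+v(n)\in\overline\Gamma$, and it never reaches a member of $\mathcal{H}$. This contradicts $n\ne0$.

(3) Note that $v(n)\in n^\perp$. Choose $x\in n^\perp$ close to $v(n)$ and on no other member of $\mathcal{H}$. Let $\Gamma_0$ be the intersection of the open half-spaces which contain $x$ and are bounded by the other members of $\mathcal{H}$. Then $v(n)\in\overline{\Gamma}_0$.

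Only finitely many walls with normal proportional to $n$ can produce a bend $n'\le n$. They are outgoing, so none of them contains $v(n)$, and we may assume that none contains $x$. Let $\Gamma_n\subset\Gamma_0$ be a cone which contains $x$ and misses these walls. As in (1), the broken lines stay in $\Gamma_n$, and there they cannot bend.

A fork also stays in $\Gamma_n$. So it has a branch $(x',n')$ with $x'\in\Gamma_0$ and with $n'\le n$ proportional to $n$. The ray $x'+\R_{\ge0}v(n')$ lies in $\Gamma_0$. Hence the branches into which $(x',n')$ splits are again of this kind. Continuing, we reach a multiple of some $e_k$ that is proportional to $n$, which is a contradiction.
\end{proof}

\begin{thm}\label{thm:equal}
We have $\varphi(p,q;n)=\alpha(p,q;n)$ for all $p,q\in\Xi$ and all $n$. Hence $Z_p\mapsto\theta_p$ is an injective ring homomorphism $\Theta\colon\Fus_{H,\Sigma}\otimes\C\to\cO(\A^\times_{G,\Sigma})$.
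\end{thm}
\begin{proof}
Both numbers are $1$ for $n=0$. Let $n\in N^+$, and assume that the equality holds for all $n'<n$. Put $D(p,q)=\varphi(p,q;n)-\alpha(p,q;n)$.

Associativity of fusion gives, for $p,q,r\in\Xi$,
\[
\sum_{n_1+n_2=n}\varphi(p,q;n_1)\,\varphi(p+q+v(n_1),r;n_2)
=\sum_{n_1+n_2=n}\varphi(q,r;n_1)\,\varphi(p,q+r+v(n_1);n_2),
\]
and the same identity holds for $\alpha$. The terms with $0<n_1<n$ are the same for $\varphi$ and $\alpha$. Indeed, their first factors agree, and if these are non-zero then the new label lies in $\Xi$. Subtracting, we get
\[
D(p,q)+D(p+q,r)=D(q,r)+D(p,q+r).
\]
So $D$ is a symmetric cocycle on $\Xi$. It defines a commutative extension of $\Xi$ by $\Q$. The group of this extension is an extension of the free abelian group $M$ by $\Q$, and hence splits. Thus there is a function $c\colon\Xi\to\Q$ with
\[
D(p,q)=c(p)+c(q)-c(p+q).
\]
We shall show that $c$ is additive.

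\emph{Step 1.} By Lemma~\ref{lem:vanish}(1), $c$ is additive on the deep points of each chamber of $\mathcal{H}$. On these points it therefore agrees with a unique homomorphism $M\to\Q$. Suppose that two chambers share a facet not contained in $n^\perp$. Applying Lemma~\ref{lem:vanish}(1) to the union of the two chambers and the open facet, we see that their homomorphisms agree. So there are only two homomorphisms $c_+$ and $c_-$, one for each half-space $\pm\langle n,\cdot\rangle>0$.

\emph{Step 2.} Let $p\in\Xi$ satisfy $\pm\langle n,p\rangle\ge0$. Since $\langle n,v(n)\rangle=0$, some chamber on that side contains $p+v(n)$ in its closure. Choose $q$ such that $q$ and $p+q$ are deep in this chamber. By Lemma~\ref{lem:vanish}(2),
\[
c(p)=c(p+q)-c(q)=c_\pm(p).
\]

\emph{Step 3.} It remains to show that $c_+=c_-$. If $n$ is not a multiple of any $e_k$, then $c$ is additive on the deep points of $\Gamma_n$ by Lemma~\ref{lem:vanish}(3). On each side of $n^\perp$ these points generate $M$, so $c_+=c_-$.

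Let $n=\ell e_k$. By Step 2, $c_--c_+$ vanishes where $p_k=0$, so it equals $\kappa p_k$ for some $\kappa\in\Q$. Take $p,q\in\Xi$ with $p_k=-1$ and $q_k=2$. By Step 2,
\[
D(p,q)=c_-(p)+c_+(q)-c_+(p+q)=-\kappa .
\]
Lemma~\ref{lem:rankone} gives $\kappa=0$.

Hence $c$ is additive and $D=0$.
\end{proof}

The labels of top cycles and of theta functions transform in the same way under mutation. So $\Theta$ does not depend on the seed, and it is equivariant for the mapping class group. It preserves the gradings by (C3).

\section{Subsurfaces and regular functions}\label{sec:sub}

\subsection{Extension of cycles}
Let $\Sigma$, $\Sigma'$ and $\Sigma''$ be as in Theorem~\ref{thm:local}. Choose a decorated triangulation containing the cutting arcs. We mark objects on the two pieces by primes, and take products over components. The index set $I'$ is a subset of $I$, which gives an inclusion $M'\subset M$.

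\begin{prop}\label{prop:local}
We have $\Xi'\subset\Xi$. For $p\in\Xi'$, the restriction map sends $\theta'_p$ to $\theta_p$.
\end{prop}
\begin{proof}
Put an extra base point on each cutting arc. A representation of the enlarged groupoid is a pair in $S'\times S''$. Each component of $\Sigma''$ contains a boundary interval of $\Sigma$. So we may choose free generators for $\Sigma''$ which include, for each extra base point, a path to a base point of $\Sigma$. We remove the extra base points by setting the holonomies along these paths equal to $1$. This gives
\[
S\cong S'\times H^l,
\]
where $H^l$ records the remaining generators of $\Sigma''$.

For $p\in\Xi'$, the closed cylinder $Z'_p\times H(\cO)^l$ is gauge invariant and has dimension $d(\lambda'(p))$. By (C5), the set $z^p\bT(\cO)$ is obtained by gluing $z^p\bT'(\cO)$ and $\bT''(\cO)$. All holonomies on $\bT''(\cO)$ are integral. Hence $C_p\subset Z'_p\times H(\cO)^l$.

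By (C3), $\lambda_m(p)$ is the sum of the weights $\lambda'(p)$ at the special points of $\Sigma'$ lying over $m$. So the two cylinders have the same dimension, and
\[
\overline{C_p}=Z'_p\times H(\cO)^l .
\]
This set is therefore a cycle. The proof of Proposition~\ref{prop:top} shows that it is a top cycle and that $p\in\Xi$.

Taking the product with the pro-smooth family $\cL^+H^l$ does not change fusion multiplicities. Hence $Z'_p\mapsto Z_p$ is a ring homomorphism. By Theorem~\ref{thm:equal}, so is $\theta'_p\mapsto\theta_p$. It agrees with the restriction map on the monomials $A^q$ with $q\in\Xi'\cap\Z_{\ge0}^{I'}$, since these are theta functions on both surfaces. Any $\theta'_p$ becomes a linear combination of such monomials after multiplication by one of them. So the two maps agree.
\end{proof}

\subsection{The image of $\Theta$}
\begin{prop}\label{prop:regular}
If $\Sigma$ is ample, then the $\theta_p$ with $p\in\Xi$ form a basis of $\cO(\A_{G,\Sigma})$.
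\end{prop}
\begin{proof}
Let $\Sigma^+$ be obtained by gluing a triangle to each boundary interval. Any two flags have a common opposite flag, so the forgetful map $\A^\times_{G,\Sigma^+}\to\A_{G,\Sigma}$ is smooth and surjective. For $p\in\Xi$, the pull-back of $\theta_p$ is a theta function of $\Sigma^+$ by Proposition~\ref{prop:local}. It is regular by (C2) and (T2). Hence $\theta_p$ is regular on $\A_{G,\Sigma}$.

Conversely, let $F\in\cO(\A_{G,\Sigma})$, and write $F=\sum c_p\theta_p$. Fix a frozen index $j$, and work in a seed with $W_j=\pm X_j$. We must show that $p_j\ge0$ whenever $c_p\ne0$.

Since $X_j$ is regular on $Y$, we have $(v_k)_j\ge0$ for all $k$. Among the labels with $c_p\neq0$ and least $p_j$, choose one, $p$, that is not obtained from another by adding an element of $v(N^+)$. By (T1), the monomial $A^p$ occurs in $F$. So it suffices to show that $F$ has no negative power of $A_j$.

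On $\Sigma^+$ the index $j$ is unfrozen, and $F$ is Laurent after the mutation at $j$. So the coefficient in $F$ of any negative power of $A_j$ is divisible by the exchange binomial. By (C5), the ratio of the two terms of this binomial involves a variable that does not belong to $\Sigma$. The coefficient involves no such variable, and therefore it vanishes.
\end{proof}

Theorem~\ref{thm:local} follows from Propositions~\ref{prop:local} and~\ref{prop:regular}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For ample $\Sigma$, combine Theorem~\ref{thm:equal} and Proposition~\ref{prop:regular}.

In general, add special points to obtain an ample surface $\Sigma^+$. By Lemma~\ref{lem:add}, $\Fus_{H,\Sigma}$ is the part of $\Fus_{H,\Sigma^+}$ of weight $0$ at the new points. Likewise, $\cO(\A_{G,\Sigma})$ is the part of $\cO(\A_{G,\Sigma^+})$ of degree $0$ at these points. We define $\Theta$ by restriction. Adding a further special point amounts to gluing a triangle. By Proposition~\ref{prop:local}, $\Theta$ thus does not depend on $\Sigma^+$. If each boundary component receives the same number of new points, then mapping classes lift to $\Sigma^+$, which gives the equivariance.

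Finally, let $\Sigma$ be triangulable, and obtain $\Sigma^+$ by gluing a triangle to each boundary interval. Every cluster of $\Sigma$ extends to a cluster of $\Sigma^+$, so positivity follows from (T2). A cluster monomial of $\Sigma$ is a theta function of $\Sigma^+$. It is regular on $\A_{G,\Sigma}$, by the surjectivity used in the proof of Proposition~\ref{prop:regular}. Hence it is the image of a top cycle.
\end{proof}

\section{Bracelets}\label{sec:bracelets}

We normalize the holonomy $\hol_\gamma$ of a twisted local system as in \cite{FG06}, so that it is conjugate to a totally positive element on the positive locus. Other conventions differ by a central element.

\subsection{The annulus}
Let $\Sigma$ be an annulus without special points, with core $\gamma$. Then $\cO(\A_{G,\Sigma})=\cO(G)^G$ has two bases: the functions $\sm_\lambda$, and the images of the top cycles. We shall show that both are orthogonal for the same pairing.

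On the dual side, a point of $S$ is a pair $(a,h)$. Here $a$ is the holonomy along one boundary circle, and $h$ is the holonomy along an arc joining the two circles. The defining conditions of $\mathrm{Gr}_{H,\Sigma}$ are $a\in H(\cO)$ and $h^{-1}ah\in H(\cO)$.

Consider the locus where $h\in H(\cO)z^\lambda H(\cO)$. This double coset has dimension $\langle2\varrho,\lambda\rangle$. For each $h$ in it, $a$ ranges over a connected subgroup of $H(\cO)$ of the same codimension. So the locus is irreducible of dimension $0$. The closures $Z^\lambda$ of these loci, for $\lambda\in P_+$, are therefore all the top cycles, and $Z^0=S(\cO)$ is the unit.

\begin{lem}\label{lem:orth}
If $Z^0$ occurs in $Z^\lambda*Z^\mu$, then $\mu=\lambda^*$.
\end{lem}
\begin{proof}
Take an arc \eqref{eq:arc} through a point of $Z^0$ at which the reduction of $a$ modulo $z$ is strongly regular semisimple. Both $a$ and $h^{-1}ah$ lie in $H(\Lambda)$, and they are strongly regular at the closed point. After a gauge transformation over $\Lambda$, both lie in $T(\Lambda)$. Then $h$ normalizes $T$. Up to a Weyl group element it therefore lies in
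\[
z^{\lambda'}(z-\varepsilon)^{\mu'}T(\Lambda),\qquad \lambda'\in W\lambda,\quad \mu'\in W\mu .
\]
Its reduction modulo $s$ is integral, so $\lambda'+\mu'=0$.
\end{proof}

\begin{prop}\label{prop:annulus}
The images of the top cycles of the annulus are the functions $\sm_\lambda(\hol_\gamma)$, $\lambda\in P_+$.
\end{prop}
\begin{proof}
Add two special points to each boundary circle. Choose a triangulation in which $\gamma$ crosses exactly two triangles. By the amalgamation formula for the holonomy \cite{FG06,FG06b,GS19}, on the positive locus $\hol_\gamma$ is conjugate to
\[
\prod_{k=1}^{2L}E_k\,\varpi_{i_k}^\vee(y_k),\qquad y_k=A^{v_k}.
\]
Here $L$ is the length of $w_0$, and $1,\dots,2L$ are distinct unfrozen indices. The sequence $(i_k)$ consists of two reduced words of $w_0$. The element $E_k$ is the exponential of a raising Chevalley generator of index $i_k$ for one word, and of a lowering generator for the other. (With the opposite convention each $y_k$ is inverted, and highest weights replace lowest weights below.)

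The trace in a representation $V$ is a sum over closed paths of weights $(\mu_k)$. In such a path, $\mu_k-\mu_{k-1}$ is a multiple of $\alpha_{i_k}$, and the path contributes a multiple of $\prod_ky_k^{\langle\varpi_{i_k}^\vee,\mu_k\rangle}$. The $y_k$ are multiplicatively independent. We draw two conclusions.

\emph{Constant terms.} A path contributes to the constant term only if $\langle\varpi^\vee_{i_k},\mu_k\rangle=0$ for all $k$. The coordinate $\langle\varpi_i^\vee,\mu_k\rangle$ changes only at steps with $i_k=i$, and every $i$ occurs. So the path is constant at the weight $0$, and the constant term of $\Tr_V$ is the dimension of the zero weight space.

Let $\tau(F)$ denote the constant term of $F\in\cO(G)^G$ in our cluster. We have shown that it is the constant term of $F$ on the maximal torus. In particular,
\[
\tau(\sm_\lambda\sm_\mu)=|W\lambda|\,\delta_{\mu,\lambda^*}.
\]
By (T1), $\tau(F)$ is also the coefficient of $1$ in the theta expansion of $F$. By Lemma~\ref{lem:orth}, each theta function in $\cO(G)^G$ therefore pairs non-trivially with at most one such theta function, under the pairing $\tau(FF')$.

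\emph{Leading terms.} Put $\ell(\lambda)=\sum_k\langle\varpi^\vee_{i_k},w_0\lambda\rangle v_k$. The constant path at the lowest weight shows that
\[
\sm_\lambda\in A^{\ell(\lambda)}\Bigl(1+\sum_{n\in N^+}\Z A^{v(n)}\Bigr).
\]
Moreover, $\ell(\mu)\in\ell(\lambda)+v(N^+)$ if and only if $\mu<\lambda$ in the dominance order. Comparing leading terms, we see that the theta functions in $\cO(G)^G$ are the $\theta_{\ell(\lambda)}$, and that
\[
\sm_\lambda=\theta_{\ell(\lambda)}+\sum_{\mu<\lambda}c_\mu\theta_{\ell(\mu)}.
\]

We now show that $\theta_{\ell(\lambda)}=\sm_\lambda$, by induction on $\langle\varrho,\lambda\rangle$. For $\mu<\lambda$, the statement holds for $\mu$ and $\mu^*$. Then $\theta_{\ell(\mu^*)}=\sm_{\mu^*}$ pairs non-trivially with $\theta_{\ell(\mu)}$, and hence with no other theta function in $\cO(G)^G$. Pairing the last display with $\sm_{\mu^*}$ gives $0=c_\mu|W\mu|$.
\end{proof}

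\subsection{General surfaces}
\begin{proof}[Proof of Theorem~\ref{thm:bracelets}]
By Theorem~\ref{thm:main}, we may add special points to $\Sigma$. Join each side of each $\gamma_i$ to $\partial\Sigma$ by a thin strip in the complement of the loops, with the strips pairwise disjoint. Add special points at the two corners of each strip on $\partial\Sigma$.

A neighbourhood of $\gamma_i$ together with its two strips is an ample annulus, cut out of $\Sigma$ by two ideal arcs. Let $\Sigma'$ be the disjoint union of these annuli. Each strip joins two different boundary circles of a component of the complement of the loops, so removing the strips does not disconnect that component. After adding more special points, each component of the remaining surface $\Sigma''$ is triangulable and contains a boundary interval of $\Sigma$, and $\Sigma$ is ample.

By Proposition~\ref{prop:annulus}, $\prod_i\sm_{\lambda_i}(\hol_{\gamma_i})$ is a theta function of $\Sigma'$. By Theorem~\ref{thm:local}, it is a theta function of $\Sigma$. Finally, a character of $G$ is a non-negative integral combination of the $\sm_\lambda$, so the positivity statement follows from Theorem~\ref{thm:main}.
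\end{proof}

\begin{thebibliography}{GHKK18}
\bibitem[And03]{And03} J.~E.~Anderson, \emph{A polytope calculus for semisimple groups}, Duke Math. J. \textbf{116} (2003), 567--588.
\bibitem[BKK21]{BKK} P.~Baumann, J.~Kamnitzer and A.~Knutson, \emph{The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures}, Acta Math. \textbf{227} (2021), 1--101.
\bibitem[FG06a]{FG06} V.~V.~Fock and A.~B.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} (2006), 1--211.
\bibitem[FG06b]{FG06b} V.~V.~Fock and A.~B.~Goncharov, \emph{Cluster $\mathcal{X}$-varieties, amalgamation, and Poisson--Lie groups}, in: Algebraic geometry and number theory, Progr. Math. \textbf{253}, Birkh\"auser, 2006.
\bibitem[Ful98]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GS15]{GS15} A.~B.~Goncharov and L.~Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. \textbf{202} (2015), 487--633.
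\bibitem[GS19]{GS19} A.~B.~Goncharov and L.~Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.
\bibitem[GHK15]{GHK15} M.~Gross, P.~Hacking and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.
\bibitem[GHKK18]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 497--608.
\bibitem[IO23]{IO23} T.~Ishibashi and H.~Oya, \emph{Wilson lines and their Laurent positivity}, arXiv:2011.14260.
\bibitem[IOS23]{IOS} T.~Ishibashi, H.~Oya and L.~Shen, \emph{$\mathscr{A}=\mathscr{U}$ for cluster algebras from moduli spaces of $G$-local systems}, arXiv:2202.03168.
\bibitem[IY23]{IY23} T.~Ishibashi and W.~Yuasa, \emph{Skein and cluster algebras of unpunctured surfaces for $\mathfrak{sl}_3$}, Math. Z. \textbf{303} (2023).
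\bibitem[IY25]{IY25} T.~Ishibashi and W.~Yuasa, \emph{Skein and cluster algebras of unpunctured surfaces for $\mathfrak{sp}_4$}, Adv. Math. (2025); arXiv:2207.01540.
\bibitem[Kam22]{Kam22} J.~Kamnitzer, \emph{Perfect bases in representation theory: three mountains and their springs}, arXiv:2201.02289.
\bibitem[KY23]{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023), 419--536.
\bibitem[MQ23]{MQ} T.~Mandel and F.~Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.
\bibitem[Mul16]{Mul16} G.~Muller, \emph{Skein and cluster algebras of marked surfaces}, Quantum Topol. \textbf{7} (2016), 435--503.
\bibitem[She22]{She22} L.~Shen, \emph{Duals of semisimple Poisson--Lie groups and cluster theory of moduli spaces of $G$-local systems}, Int. Math. Res. Not. IMRN (2022).
\bibitem[Zhu17]{Zhu17} X.~Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, IAS/Park City Math. Ser. \textbf{24} (2017), 59--154.
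\end{thebibliography}

\end{document}
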